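\documentclass[11pt, reqno]{amsart}
\usepackage[letterpaper, hmarginratio=1:1]{geometry}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Irreducibility of the characteristic polynomial of sparse random graphs}
\author{Claude}
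\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the characteristic polynomial of the Erd\H{o}s--R\'enyi graph becomes irreducible over $\Q$ at the moment the last isolated vertex disappears, and that its Galois group then contains the alternating group. For $p\ge\gamma\log n/n$ with any fixed $\gamma>0$, all eigenvalues other than those of trees with at most $1/\gamma$ vertices are simple and Galois conjugate. We also show that adding a random graph of average degree $(1+\eps)\log n$ to any symmetric integer matrix, even one with exponentially large entries, makes its characteristic polynomial irreducible. The proofs count eigenvalues modulo primes of polynomial size and use the recent zero-free half-plane for Dedekind zeta functions.
\end{abstract}

\maketitle

{\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

For a random symmetric matrix with discrete entries, even the positivity of the eigenvalue gaps is a delicate question. Tao and Vu \cite{TV} proved that dense random matrices and graphs have simple spectrum, answering a question of Babai. Nguyen, Tao, and Vu \cite{NTV} gave tail bounds for the gaps, and Campos, Jenssen, Michelen, and Sahasrabudhe \cite{CJMS} showed that a repeated eigenvalue is exponentially unlikely.

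Sparse matrices are harder. Luh and Vu \cite{LV} proved that the Erd\H{o}s--R\'enyi graph $G(n,p)$ has simple spectrum for $p\ge n^{-1+\eps}$. Lopatto and Luh \cite{LL} obtained gap estimates for $p\ge C\log^{7+\nu}n/n$, and showed in the same range that no eigenvector has a zero coordinate. The evident obstruction to both properties is the presence of isolated vertices, which disappear at $p=\log n/n$. For the single eigenvalue $0$ this is known to be the only obstruction, by work of Costello and Vu \cite{CV}, Addario-Berry and Eslava \cite{AE}, and Basak and Rudelson \cite{BR}.

Nonsingularity, simple spectrum, and non-vanishing of eigenvectors all follow from one stronger property, the irreducibility of the characteristic polynomial over $\Q$. Babai in the 1970s, and later Vu and Wood, conjectured that this property is typical of discrete random matrices (see \cite{E}). Eberhard \cite{E} proved the conjecture for matrices with independent entries under the extended Riemann hypothesis, adapting the method of Breuillard and Varj\'u \cite{BV} for random polynomials. Ferber, Jain, Sah, and Sawhney treated the dense symmetric case.

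\begin{theorem}[{\cite[Theorem 1.1]{FJSS}}]
Assume the Riemann hypothesis for all Dedekind zeta functions. The characteristic polynomial of a uniformly random symmetric $n\times n$ sign matrix is irreducible with probability at least $1-2\exp(-cn^{1/4})$.
\end{theorem}

The hypothesis enters only through an effective prime ideal theorem, for which any fixed zero-free half-plane suffices. Such a half-plane is now available. It was obtained for Dirichlet $L$-functions in \cite{OAI}, and for all Dedekind zeta functions by Cureton and Thorner \cite{CT}.

The probabilistic half of these arguments depends on density. One must show that a given residue is an eigenvalue modulo a prime $q$ with probability at most $(1+o(1))/q$, where $q$ is at least a large power of $n$. Near $p=\log n/n$, a row vanishes entirely with probability about $1/n$, which is far larger than $1/q$.

Our main contribution is to prove this estimate down to the connectivity threshold, and a constant factor below it. This identifies the exact moment at which a random graph acquires an irreducible characteristic polynomial. The argument uses no bound on the operator norm beyond a very weak one at the final step, so it also applies after adding a deterministic integer matrix.

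\section{Main Results}

\begin{definition}
Let $A_n$ be the adjacency matrix of $G(n,p)$. Let $F_n$ be a deterministic symmetric $n\times n$ integer matrix, and set $M_n=F_n+A_n$. We write $\chi_M(t)=\det(t-M)$, and $\Alt(N)$ for the alternating group.
\end{definition}

All $o(1)$ terms below are uniform in $p$ and $F_n$.

\begin{theorem}\label{thm:graph}
Fix $\gamma>0$ and let $\gamma\log n/n\le p\le 1/2$. With probability $1-o(1)$ we have $\chi_{A_n}=fg$ for monic $f,g\in\Z[t]$ with the following properties.
\begin{enumerate}[(i)]
\item The polynomial $f$ is irreducible over $\Q$, has degree $N=n-o(n)$, and has Galois group containing $\Alt(N)$.
\item Every root of $g$ is an eigenvalue of a tree with at most $1/\gamma$ vertices.
\end{enumerate}
If $\gamma>1/2$, then $g=t^i$, where $i$ is the number of isolated vertices.
\end{theorem}

The factor $g$ cannot be avoided: when $p=\gamma\log n/n$, every tree with fewer than $1/\gamma$ vertices appears as a component with high probability. The classical limit law for isolated vertices gives the sharp threshold.

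\begin{corollary}
If $np=\log n+x$ with $x$ fixed, then $\P(\chi_{A_n}\text{ is irreducible})\to\exp(-e^{-x})$. For $p\le1/2$, this probability tends to $1$ if and only if $np-\log n\to\infty$.
\end{corollary}

\begin{theorem}\label{thm:hitting}
Add the edges of the complete graph on $n$ vertices in a uniformly random order. With probability $1-o(1)$, the first graph without isolated vertices has an irreducible characteristic polynomial whose Galois group contains $\Alt(n)$.
\end{theorem}

Every earlier graph in the process has a characteristic polynomial divisible by $t$.

In \cite[Section 2]{LL}, perturbations of an arbitrary matrix are singled out as being beyond the reach of net arguments. The next theorem gives simple spectrum, and much more, for integer matrices.

\begin{theorem}\label{thm:perturb}
Fix $\gamma>1$ and $b\ge1$. Let $\gamma\log n/n\le p\le1/2$, and suppose the entries of $F_n$ are at most $\exp(n^b)$ in absolute value. With probability $1-o(1)$, the polynomial $\chi_{M_n}$ is irreducible over $\Q$ and its Galois group contains $\Alt(n)$.
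\end{theorem}

\begin{remark}
Taking $F_n=I-J$, where $J$ is the all-ones matrix, and passing to the complement shows that the same conclusion holds for $G(n,p)$ when $1/2\le p\le1-\gamma\log n/n$ and $\gamma>1$.
\end{remark}

\begin{remark}
The proofs rely on the zero-free half-plane of \cite{CT}, stated as Theorem~\ref{thm:CT} below. Any fixed half-plane would do, and the probabilistic estimates do not use it. We do not decide between the alternating and symmetric groups, we do not treat $np=o(\log n)$, and we do not improve the quantitative gap bounds of \cite{LL}.
\end{remark}

\subsection{Non-degeneration of Gaps and Eigenvectors}
Given an eigenvector of a graph, a \emph{weak nodal domain} is a maximal connected set on which it does not change sign. A \emph{strong nodal domain} is one on which it has constant nonzero sign. Dekel, Lee, and Linial \cite{DLL} asked whether the two notions agree for random graphs. This was proved in \cite{NTV} for constant $p$, and in \cite{LL} for $np\ge C\log^{7+\nu}n$.

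\begin{corollary}\label{cor:vectors}
In the setting of Theorem~\ref{thm:hitting} or Theorem~\ref{thm:perturb}, the following hold with probability $1-o(1)$.
\begin{enumerate}[(i)]
\item The spectrum is simple, and the differences $\lambda_i-\lambda_j$ with $i\ne j$ are all distinct.
\item The coordinates of every eigenvector are linearly independent over $\Q$. In particular none is zero, so weak and strong nodal domains coincide.
\end{enumerate}
\end{corollary}

Section~\ref{s:strategy} describes the proof. Sections~\ref{s:sparse} and \ref{s:spread} study approximate eigenvectors modulo a prime. Section~\ref{s:proofs} counts eigenvalues and deduces the results above.

\section{Proof Strategy}\label{s:strategy}

We use the reduction of \cite{BV,E}. By the prime ideal theorem, the average over primes $q$ of the number of $4$-tuples of distinct roots of a polynomial in $\F_q$ is the number of Galois orbits on $4$-tuples of its distinct complex roots. For our polynomials it suffices to average over $q\asymp n^a$, with $a$ a large constant. We therefore want to show that four given residues are all eigenvalues modulo $q$ with probability at most $(1+o(1))q^{-4}$.

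Let $M_j$ be the top-left $j\times j$ minor of $M_n$, and write
\begin{equation}\label{e:border}
M_{j+1}=\begin{pmatrix}M_j&x+x^*\\(x+x^*)^T&m_{j+1,j+1}\end{pmatrix},
\end{equation}
where $x$ is a Bernoulli vector and $x^*$ comes from $F_n$. As in \cite{CTV,Ma,FJSS}, we follow the corank of $M_j-\lambda$ as $j$ grows. Its changes are governed by linear and quadratic equations in $x$. After decoupling, both kinds are controlled by exponential sums over the coordinates of vectors $w$ for which $(M_j-\lambda)w$ has boundedly many nonzero entries. A typical row has at least $c\log n$ ones. So it is enough to bound the normalized sums by a small constant $\eps$, since $\eps^{c\log n}$ is then a large negative power of $q$.

The main work is to obtain this bound for all such $w$. The vectors that violate it form a proportion $e^{-cn}$ of $\F_q^n$, and each row equation is worth a factor $1/q=e^{-\Theta(\log n)}$. A union bound can therefore waste only a small multiple of $n/\log n$ rows. Symmetry makes this difficult, because each edge lies in two rows and can be used by only one.

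We proceed in two stages, as does \cite{FJSS}. First, a weighted form of the counting argument of Ferber, Jain, Luh, and Samotij \cite{FJLS} shows that sums of boundedly many coordinates of $w$ are nearly as spread out as possible. Here we choose which rows use which edges according to the additive structure of $w$. Second, we let a very small seed set serve a larger set of rows, which in turn serves almost all the others. This wastes few enough rows to compute the probability that $w$ is an approximate eigenvector to within a factor $e^{\delta n}$, for any $\delta>0$.

\section{Sparse and Almost Constant Vectors}\label{s:sparse}

\subsection{Parameters}
Write $A=A_n$, $F=F_n$, and $d=np$. We may assume $\gamma\le2$, and we treat two cases together.
\begin{itemize}
\item \emph{Case I:} $\gamma>1$, and $F$ is as in Theorem~\ref{thm:perturb}.
\item \emph{Case II:} $\gamma\le1$, $F=0$, and $b=1$.
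\end{itemize}
Let $K=\lfloor1/\gamma\rfloor$, and let $\Pi$ be the product of the characteristic polynomials of all trees with at most $K$ vertices. In Case I, $K=0$ and $\Pi=1$. Fix $\gamma'\in(\gamma/2,\gamma)$ with $(K+1)\gamma'>1$, and set
\[
a=32(b+8),\qquad h=2\lceil21a/\gamma\rceil,\qquad
s_0=\begin{cases}n^{1-\gamma'/2}&\text{if }d\le\log^2n,\\0&\text{otherwise.}\end{cases}
\]
The letter $q$ always denotes a prime in $[n^a/2,n^a]$. A residue $\lambda\in\F_q$ is \emph{admissible} if $\Pi(\lambda)\ne0$. An event holds \emph{with overwhelming probability} if it fails with probability $O(n^{-C})$ for every $C$.

Let $\eta\in(0,1/10)$ be a constant and $n_0=\lceil(1-\eta)n\rceil$. For $S\subset[n]$, let $u(S)$ be the number of vertices of $[n_0]\setminus S$ with exactly one neighbor in $S$. If $1\le|S|\le s_0$, then $u(S)$ is binomial with mean $(1-\eta-o(1))d|S|$. By Chernoff's bound, we can fix $\eta$ so small that $(1-\eta)\gamma>\gamma'$ and
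\begin{equation}\label{e:unique}
\P\big(u(S)<\eta d|S|\big)\le n^{-\gamma'|S|}\qquad\text{for }1\le|S|\le s_0.
\end{equation}

\begin{definition}
Let $n_0\le j\le n$ and $\lambda\in\F_q$. A vector $w\in\F_q^j$ is a \emph{$\lambda$-quasimode} of $M_j$ if $(M_j-\lambda)w$ has at most $h$ nonzero coordinates. It is \emph{sparse} if $|\supp w|\le s_0$.
\end{definition}

Propositions~\ref{p:constant} and \ref{p:structure} concern a single minor $M_j$, and we write their proofs for $j=n$. For other $j$, replace $n$ by $j$ and $\gamma$ by $(1-\eta)\gamma$, keeping $q$ and $s_0$ unchanged.

\subsection{Bounds for almost constant and sparse vectors}

\begin{lemma}\label{l:forms}
Let $L_1,\dots,L_N$ be independent random linear forms on $\F_q^m$, with $N\ge m$. Let $\mathcal W\subset\F_q^m$, and suppose $\P(L_i(w)=0)\le1-\pi$ for all $i$ and all $w\in\mathcal W$. Then the forms have a common zero in $\mathcal W$ with probability at most $\binom Nm(1-\pi)^{N-m}$.
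\end{lemma}

\begin{proof}
Some $m$ of the forms span all of them. Fix their indices, reveal them, and choose a common zero in $\mathcal W$. The other $N-m$ forms must vanish at it.
\end{proof}

\begin{proposition}\label{p:constant}
There is $\eps_1>0$ such that, with overwhelming probability, no non-sparse quasimode of $M_j$ is constant on $(1-\eps_1)j$ or more coordinates.
\end{proposition}

\begin{proof}
Fix $\lambda$ and a set of $h$ rows outside which $(M_n-\lambda)w$ vanishes. There are polynomially many choices.

Suppose first that $w$ equals $c\ne0$ outside a set $S$ of size $\lfloor\eps_1n\rfloor$. Fix $U\subset S^c$ of size $\lfloor n/4\rfloor$, and condition on all entries except those joining $U$ to $(S\cup U)^c$. The rows outside $S\cup U$ give independent linear forms in $(c,w|_S)$. When $c\ne0$, each vanishes for at most one value of the number of neighbors in $U$, hence with probability at most $1/2$. By Lemma~\ref{l:forms} and a union bound over $S$, the total probability is at most $\binom n{|S|}\binom n{|S|+1}2^{-n/2}$. This is exponentially small if $\eps_1$ is small.

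Now suppose $w$ has support $S$ of size $s$, with $s_0<s\le\eps_1n$. The rows outside $S$ give independent linear forms in $w|_S$. Let $\alpha>0$ be a small constant, and put $s'=\min(s,\max(1,\lfloor\alpha/p\rfloor))$. In a given row, condition on all but $s'$ of the entries in $S$. The outcomes with no edge and with exactly one edge among these $s'$ give different values of the form. So Lemma~\ref{l:forms} applies with $\pi=(1-\alpha)\min(sp,\alpha/2)$, and the probability is at most
\[
\sum_{s_0<s\le\eps_1n}\binom ns^2\exp\big(-(1-\alpha)\min(sp,\alpha/2)(n-2s-h)\big).
\]
The terms with $sp>\alpha/2$ are exponentially small if $\eps_1$ is small in terms of $\alpha$. The others are at most $\exp\big(2s\log(en/s)-(1-2\alpha)sd\big)$. If $s_0=0$, this is at most $\exp(-cs\log^2n)$. Otherwise $2\log(en/s)\le\gamma'\log n+2$. For small $\alpha$ the term is then at most $n^{-cs}$, with $s>n^{1-\gamma'/2}$.
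\end{proof}

\begin{proposition}\label{p:sparse}
With probability $1-o(1)$ there is a set $B\subset[n]$ with $|B|\le n^{1-\gamma/2}$ such that the following holds for all $q$, all $n_0\le j\le n$, and all admissible $\lambda$. If $w\ne0$ is a sparse $\lambda$-quasimode of $M_j$, then $(M_j-\lambda)w$ is nonzero and is supported in $B$.
\end{proposition}

\begin{proof}
We may assume $d\le\log^2n$. With probability $1-o(1)$, all degrees are at most $\log^3n$ and no two vertices have three common neighbors. Write $S=\supp w$ and $s=|S|$.

\emph{Case I.} We show that no such $w$ exists. Since $\gamma'>1$, \eqref{e:unique} lets us assume that $u(S)\ge\eta ds$ for all $S$ with $s\le s_0$.

For fixed $S$ and $q$, consider the vectors $(Fv)|_{[n_0]\setminus S}$ with $\supp v\subset S$ that have at most $2s\log^3n$ nonzero coordinates. Let $Y_S$ be the union of their supports. These vectors span a space of dimension at most $s$, so $|Y_S|\le2s^2\log^3n$. The set $Y_S$ is deterministic. The probability that at least $m=\lceil\eta ds/2\rceil$ edges join $S$ to $Y_S$ is at most
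\[
(es|Y_S|p/m)^m\le\big(s^2(\log n)^{O(1)}/n\big)^m\le n^{-cm},
\]
because $s\le n^{1-\gamma'/2}$. By a union bound, we may assume this happens for no $S$ and $q$.

If $w$ is a quasimode, then $Fw=-Aw$ on all but $h$ vertices of $[n_0]\setminus S$. Hence $(Fw)|_{[n_0]\setminus S}$ has at most $2s\log^3n$ nonzero coordinates, and is supported in $Y_S$. It is nonzero at $u(S)-h\ge m$ or more neighbors of $S$, which is a contradiction.

\emph{Case II.} Here $u(S)\le h$. Call a component of the graph induced on $S$ \emph{small} if it is a tree with at most $K$ vertices. If $(A_j-\lambda)w$ vanishes on a component, then $\lambda$ is an eigenvalue of that component modulo $q$, so the component is not small. Thus the number of small components is at most $|\supp((A_j-\lambda)w)|$.

The expected number of connected $m$-sets is at most $n(ed)^m$. For $m\le K$, the expected number that contain a cycle is $O(d^m)$. The variable $u(S)$ is independent of the edges inside $S$. So by \eqref{e:unique}, the expected number of $s$-sets with $u(S)\le h$ and at most $l$ small components is at most
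\[
n^{l+s/(K+1)}(Cd)^sn^{-\gamma's}\le n^{l-cs}.
\]
With probability $1-o(1)$, there is therefore no such set with $l=0$, and none with $l\le h$ and $s>s_1$, for a constant $s_1$.

It follows that $(A_j-\lambda)w\ne0$ and $s\le s_1$. Each vertex of $S$ then has at most $h+3s_1<\eta d$ neighbors in $[n_0]$. Let $B$ consist of the vertices with fewer than $\eta d$ neighbors in $[n_0]$, together with their neighbors. It contains the support of $(A_j-\lambda)w$. By \eqref{e:unique} and Markov's inequality, $|B|\le n^{1-\gamma/2}$ with probability $1-o(1)$.
\end{proof}

\section{Spread Vectors}\label{s:spread}

The goal of this section is Proposition~\ref{p:structure}, which bounds the exponential sums of non-sparse quasimodes. We handle up to four eigenvalues at once. Let $1\le k\le4$, $V=\F_q^k$, and $Q=q^k\le n^{4a}$. We view a $k$-tuple of vectors as a function $w\colon[n]\to V$. Put $e(x)=\exp(2\pi ix/q)$ and $D=100a$.

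\subsection{Small Ball Probability}
For nonempty $U\subset[n]$ and $\theta\in V$, define
\[
\phi_U(\theta)=\frac1{|U|}\sum_{l\in U}e(\theta\cdot w(l)),\qquad
\rho_r(U)=\frac1Q\sum_{\theta\in V}|\phi_U(\theta)|^r,\qquad\rho(U)=\rho_{2D}(U).
\]
By Fourier inversion, a sum of $r$ independent samples from $w|_U$ takes any given value with probability at most $\rho_r(U)$. Moreover, $\rho(U)$ is the probability that two independent sums of $D$ samples are equal. In particular,
\begin{equation}\label{e:subset}
\rho(U)\ge1/Q,\qquad\rho(U')\le(|U|/|U'|)^{2D}\rho(U)\quad\text{for }U'\subset U.
\end{equation}

\begin{lemma}\label{l:sample}
Let $U'$ be a uniformly random subset of $U$ of a given size, at least $\sqrt n/4$. With overwhelming probability, $\max_\theta|\phi_{U'}(\theta)-\phi_U(\theta)|\le n^{-1/5}$, and $\rho_r(U')\le(1+o(1))\rho_r(U)$ for all $2D\le r\le\log n$.
\end{lemma}

\begin{proof}
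The first claim is Hoeffding's inequality for sampling without replacement \cite{Ho}. For the second, if $|\phi_U(\theta)|\ge n^{-1/10}$, then $|\phi_{U'}(\theta)|^r\le(1+o(1))|\phi_U(\theta)|^r$. The remaining $\theta$ contribute at most $(2n^{-1/10})^{2D}=o(1/Q)$ to $\rho_r(U')$.
\end{proof}

The next lemma is our tensorization step.

\begin{lemma}\label{l:rows}
Let $R$ be an ordered set of vertices. For each $i\in R$, let $z_i\in V$, let $2D\le r_i\le\log n$, and let $U_i$ be a set of at least $\sqrt n$ vertices that contains neither $i$ nor any earlier element of $R$. Condition on all entries of $A$ other than the pairs $\{i,l\}$ with $i\in R$ and $l\in U_i$. Then
\[
\P\big(\text{each }i\in R\text{ has }(Aw)(i)=z_i\text{ and at least }r_i\text{ neighbors in }U_i\big)\le\prod_{i\in R}(1+o(1))\rho_{r_i}(U_i).
\]
\end{lemma}

\begin{proof}
Reveal the edges from $i$ to $U_i$, taking $i\in R$ in order. When we reach $i$, these edges are fresh and the rest of row $i$ is known. So it suffices to treat one row.

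With overwhelming probability, $i$ has at most $3|U_i|/4$ neighbors in $U_i$. Condition on their number, list them in random order, and reveal all but the last $r_i$. The set $U'$ of vertices of $U_i$ not yet listed is a uniformly random subset of size at least $|U_i|/4$. The last $r_i$ neighbors are uniformly random distinct elements of $U'$. Their law is at most $1+o(1)$ times the law of independent samples from $U'$. Now apply Lemma~\ref{l:sample}.
\end{proof}

Longer sums are less concentrated. The proof is the level set argument of Hal\'asz \cite{H}.

\begin{lemma}\label{l:gain}
Let $c\in(0,1)$. Suppose that for every $\theta\ne0$, the function $\theta\cdot w$ takes each value on at most $(1-c)|U|$ elements of $U$. Then for $r\ge2D$,
\[
\rho_r(U)\le\frac1Q+\frac{C\rho(U)}{\sqrt r},
\]
where $C$ depends only on $c$ and $D$.
\end{lemma}

\begin{proof}
Let $\Lambda_\tau=\{\theta:1-|\phi_U(\theta)|^2\le\tau\}$ and $\tau_0=c/2$. For independent samples $W,W'$ from $w|_U$,
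\[
1-|\phi_U(\theta)|^2=\tfrac12\E|1-e(\theta\cdot(W-W'))|^2 .
\]
The square root of this function is subadditive, so the $m$-fold sumset of $\Lambda_\tau$ lies in $\Lambda_{m^2\tau}$.

The average of $|\phi_U|^2$ on any line through $0$ is at most $1-c$. Hence $\Lambda_{\tau_0}$ contains no nonzero subgroup. If $m^2\tau\le\tau_0$, the $m$-fold sumset of $\Lambda_\tau$ contains $0$ and therefore has trivial stabilizer. Kneser's theorem \cite[Theorem 5.5]{TVb} gives $m(|\Lambda_\tau|-1)\le|\Lambda_{\tau_0}|$. Since $|\Lambda_{\tau_0}|\le2^DQ\rho(U)$, we obtain
\[
|\Lambda_\tau|-1\le C\sqrt\tau\,Q\rho(U)\qquad(0<\tau\le\tau_0).
\]
Integrating against $(r/2)e^{-r\tau/2}\,d\tau$ shows that the nonzero $\theta\in\Lambda_{\tau_0}$ contribute at most $C\rho(U)/\sqrt r$ to $\rho_r(U)$. Those outside $\Lambda_{\tau_0}$ contribute at most $(1-\tau_0)^{r/2-D}\rho(U)$.
\end{proof}

\subsection{Counting Structured Vectors}
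Define $\sigma_s(w)=\min_{|T|\ge s}\rho(T)$, which is nondecreasing in $s$. The following lemma is a weighted version of the double counting argument of \cite{FJLS}.

\begin{lemma}\label{l:count}
For $\sqrt n\le m<n$,
\[
\sum_{w\in V^n}\ \prod_{s=m+1}^n\sigma_s(w)\le4^nQ^m.
\]
\end{lemma}

\begin{proof}
For $T\subset[n]$, let $\nu_T$ be the law of a sum of $D$ independent samples from $w|_T$ minus a sum of $D-1$ further samples. It depends only on $w|_T$.

Let $|T|=s>m$, and draw $2D$ independent indices from $T$. Call a position \emph{single} if its index appears only once. Fewer than $D$ positions are single with probability $O(s^{-D/2})\le1/(2Q)\le\rho(T)/2$. So with probability at least $\rho(T)/2$, the first $D$ and last $D$ samples have equal sums and at least half the positions are single. By symmetry, with probability at least $\rho(T)/4$ the sums are equal and the first position is single. Hence
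\[
\sum_{i\in T}\nu_{T\setminus\{i\}}(w(i))\ge\frac s4\,\sigma_s(w).
\]

For a sequence of distinct indices $i_n,i_{n-1},\dots,i_{m+1}$, let $T_{s-1}=[n]\setminus\{i_n,\dots,i_s\}$. Iterating the last inequality gives
\[
\sum_{i_n,\dots,i_{m+1}}\ \prod_{s=m+1}^n\nu_{T_{s-1}}(w(i_s))\ge\frac{n!}{m!}\,4^{-n}\prod_{s=m+1}^n\sigma_s(w).
\]
For each of the $n!/m!$ sequences, sum the product on the left over $w(i_n)$, then over $w(i_{n-1})$, and so on. Each of these sums equals $1$, and the remaining $m$ coordinates contribute $Q^m$.
\end{proof}

\subsection{Expansion}

\begin{lemma}\label{l:expand}
Fix $\delta>0$, and let $\eps_0>0$ be a sufficiently small constant. With overwhelming probability, the following hold for every nonempty $U\subset[n]$.
\begin{enumerate}[(a)]
\item At most $20n/(p|U|)$ vertices outside $U$ have fewer than $p|U|/2$ neighbors in $U$.
\item If $|U|\ge(1-2\eps_0)n$, then at most $\delta n/\log n$ vertices outside $U$ have fewer than $d/4$ neighbors in $U$.
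\item If $|U|=\lceil\delta n/\log n\rceil$, then at least $2\eps_0n$ vertices outside $U$ have at least $2D$ neighbors in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Vertices outside $U$ have independent degrees into $U$, and each degree is below $p|U|/2$ with probability at most $e^{-p|U|/8}$. So (a) fails with probability at most $4^ne^{-5n/2}$. Similarly, (b) fails with probability at most $e^{o(n)}\binom n{\lfloor2\eps_0n\rfloor}e^{-\delta\gamma n/10}$.

In (c) we have $p|U|\ge\delta\gamma$. Each vertex therefore has $2D$ neighbors in $U$ with probability bounded below, and by at least $5\eps_0$ if $\eps_0$ is small. Chernoff's bound then beats the $e^{o(n)}$ choices of $U$.
\end{proof}

\subsection{Eigenvector Bound}

\begin{proposition}\label{p:structure}
Fix $\eps>0$ and $k\le4$. With overwhelming probability, the following holds. If $\lambda_1,\dots,\lambda_k\in\F_q$ are distinct and each $w_i$ is a non-sparse $\lambda_i$-quasimode of $M_j$, then $w=(w_1,\dots,w_k)$ satisfies
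\[
|\phi_{[j]}(\theta)|\le\eps\qquad\text{for all }\theta\in\F_q^k\setminus\{0\}.
\]
\end{proposition}

\begin{proof}
We use induction on $k$. Let $\eps_1<1/100$ be as in Proposition~\ref{p:constant}, and so small that $(4\eps_1)^{\lfloor\gamma\log n/50\rfloor}\le n^{-4a}$. Put $\delta=\eps^2/(100a)$, choose $\eps_0\le\eps_1/10$ as in Lemma~\ref{l:expand}, and work on the event of that lemma.

We fix the $\lambda_i$, at a polynomial cost. Outside at most $4h$ \emph{exceptional} rows, the quasimode equations prescribe $(Aw)(i)$ in terms of $w$. Exceptional rows are left out of every set of rows to which we apply Lemma~\ref{l:rows}.

\medskip
\noindent\emph{Step 1: no combination $\theta\cdot w$ with $\theta\ne0$ is constant on $(1-\eps_1)n$ coordinates.}
For $k=1$ this is Proposition~\ref{p:constant}. Let $k\ge2$, and apply the inductive hypothesis with $\eps_1$ in place of $\eps$. It covers every $\theta$ with a zero coordinate. After rescaling the $w_i$, we may thus suppose that $v=w_1+\dots+w_k$ equals a constant $c$ outside a set $S$ of size $\lfloor\eps_1n\rfloor$.

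The vector $y=\sum_i(M_n-\lambda_i)w_i$ has at most $4h$ nonzero coordinates, and
\[
(M_n-\lambda_1)v=y+\sum_{i\ge2}(\lambda_i-\lambda_1)w_i.
\]
Fix $S$, $v$, $y$, $w_3,\dots,w_k$, and a value for the degree vector $A\one$. The number of choices is at most $C^nn^nq^{(k-2+\eps_1)n}$. Condition on the edges meeting $S$. Then $Av=cA\one+A(v-c\one)$ is determined, and hence so is $w_2$.

By induction, we need only consider the case in which $w'=(w_2,\dots,w_k)$ has $|\phi_{[n]}|\le\eps_1$ at all nonzero frequencies. Then $|\phi_{S^c}|\le3\eps_1$ there. By Lemma~\ref{l:sample}, we can fix $U\subset S^c$ of size $\lceil n/20\rceil$ with $|\phi_U|\le4\eps_1$ there. For $r'=\lfloor\gamma\log n/50\rfloor$, this gives $\rho_{r'}(U)\le2q^{1-k}$.

By Lemma~\ref{l:expand}(a), at least $0.9n$ non-exceptional vertices outside $S\cup U$ have at least $r'$ neighbors in $U$. Apply Lemma~\ref{l:rows} to $w'$ and these rows, and sum over the possible sets of rows. The total probability is at most
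\[
C^nn^nq^{(k-2+\eps_1)n-0.9(k-1)n}\le C^nn^nq^{-0.6n},
\]
which is negligible.

\medskip
For the other two steps, put
\[
L=(\log n)^{1/10},\qquad r=\lfloor(\log n)^{1/2}\rfloor,\qquad n_1=\lceil(1-\eps_0)n\rceil,\qquad m=\Big\lceil\frac{n\log\log\log n}{\log n}\Big\rceil.
\]

\noindent\emph{Step 2: $\sigma_{n_1}(w)\le L/Q$.}
Fix $w$ that satisfies the conclusion of Step 1 and has $\sigma_{n_1}>L/Q$. Choose $T_1$ with $|T_1|\ge n_1$ and $\rho(T_1)=\sigma_{n_1}$. By Lemma~\ref{l:sample}, choose $T_2$ with $|T_2|=m$ and $\rho(T_2)\le2\sigma_m$. Both sets depend only on $w$.

Since $pm\to\infty$, Lemma~\ref{l:expand}(a) provides a set $R_2$ of $n_1$ non-exceptional vertices outside $T_2$, each with at least $2D$ neighbors in $T_2$. Let $R'=[n]\setminus(T_2\cup R_2)$ and $U=T_1\setminus R'$, so that $|U|\ge(1-2\eps_0)n$. By Lemma~\ref{l:expand}(b), there is a set $R_1\subset R'$ of at least $n-n_1-2m$ non-exceptional vertices, each with at least $r$ neighbors in $U$.

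By Step 1, Lemma~\ref{l:gain} applies to $U$ with $c=\eps_1/2$. Together with \eqref{e:subset}, it gives
\[
\rho_r(U)\le\frac1Q+\frac{C\sigma_{n_1}}{\sqrt r}\le\frac{C\sigma_{n_1}}L.
\]
Apply Lemma~\ref{l:rows}, taking first the rows of $R_1$ with target $U$, and then the rows of $R_2$ with target $T_2$. There are at most $3^n$ choices of $(R_1,R_2)$, and $\sigma_{n_1}\ge1/Q$. So $w$ satisfies the quasimode equations with probability at most
\[
C^n\sigma_m^{n_1}\Big(\frac{\sigma_{n_1}}L\Big)^{n-n_1-2m}\le C^nQ^{2m}L^{-\eps_0n/2}\prod_{s=m+1}^n\sigma_s(w).
\]
By Lemma~\ref{l:count}, the sum over $w$ is at most
\[
C^nQ^{3m}L^{-\eps_0n/2}=\exp\big(O(n\log\log\log n)-cn\log\log n\big)\le e^{-n}.
\]

\noindent\emph{Step 3: the bound on $\phi_{[n]}$.}
Fix $w$ with a set $T$ such that $|T|\ge n_1$ and $\rho(T)\le L/Q$. We first observe that any set $U$ with $\rho(U)=O(L/Q)$ satisfies
\begin{equation}\label{e:flat}
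\rho_r(U)\le(1+o(1))/Q.
\end{equation}
Indeed, suppose $\theta\ne0$ and $\theta\cdot w$ takes some value on a proportion $\pi$ of $U$. Then $\pi^{2D}\le q^{-1}\sum_{s\in\F_q}|\phi_U(s\theta)|^{2D}=O(L/q)$. So Lemma~\ref{l:gain} applies, and $L=o(\sqrt r)$.

We now build three layers of rows. By Lemma~\ref{l:sample}, choose a seed $S_0\subset T$ of size $\lceil\delta n/\log n\rceil$ with $\rho(S_0)\le2L/Q$. By Lemma~\ref{l:expand}(c), at least $\eps_0n$ vertices of $T\setminus S_0$ have at least $2D$ neighbors in $S_0$. By \eqref{e:subset} and Lemma~\ref{l:sample}, these vertices contain a set $S_1$ of size $\lceil n(\log n)^{-1/4}\rceil$ with $\rho(S_1)=O(L/Q)$.

Let $R_2$ be the set of vertices outside $S_0\cup S_1$ with at least $r$ neighbors in $S_1$, and let $R'=[n]\setminus(S_0\cup S_1\cup R_2)$. Lemma~\ref{l:expand}(a) gives $|R'|=o(n)$. Put $U=T\setminus R'$, so that $\rho(U)=O(L/Q)$. By Lemma~\ref{l:expand}(b), all but $\delta n/\log n$ vertices of $R'$ have at least $r$ neighbors in $U$. Call the set of these vertices $R_1$.

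Apply Lemma~\ref{l:rows} to $R_1$ with target $U$, then $R_2$ with target $S_1$, and finally $S_1$ with target $S_0$. By \eqref{e:flat}, each row of $R_1\cup R_2$ contributes a factor $(1+o(1))/Q$. Each row of $S_1$ contributes at most $3L/Q$, and $(3L)^{|S_1|}=e^{o(n)}$. At most $3\delta n/\log n$ rows are unused. The sets $S_0,S_1,R',R_1$ have size $o(n)$, so there are $e^{o(n)}$ ways to choose them. Hence $w$ satisfies the quasimode equations with probability at most
\[
Q^{-n}Q^{3\delta n/\log n}e^{o(n)}\le Q^{-n}e^{\eps^2n/8+o(n)}.
\]
By Hoeffding's inequality, at most $4Q^{n+1}e^{-\eps^2n/4}$ functions $w$ have $|\phi_{[n]}(\theta)|>\eps$ for some $\theta\ne0$. A union bound completes the proof.
\end{proof}

\section{Proofs of Main Results}\label{s:proofs}

\subsection{Eigenvalues Modulo a Prime}
Fix $\eps>0$ so small that
\[
\eps\le\eta/20,\qquad\frac1{5\eps}\ge25+\deg\Pi,\qquad(2\eps)^{\gamma\log n/5}\le n^{-10a}.
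\]
Say that $M_j$ is \emph{good} at $q$ if it satisfies the conclusion of Proposition~\ref{p:structure} for all $k\le4$, and the conclusion of Proposition~\ref{p:sparse} for some set $B$ of size at most $n^{1-\gamma/2}$. This is a property of $M_j$ alone. With probability $1-o(1)$, every $M_j$ with $n_0\le j\le n$ is good at every $q$. Let $\kappa_j(\lambda)$ be the corank of $M_j-\lambda$ over $\F_q$.

\begin{lemma}\label{l:corank}
If $M_j$ is good at $q$, then $\kappa_j(\lambda)\le5\eps n$ for every $\lambda\in\F_q$.
\end{lemma}

\begin{proof}
Otherwise, the kernel vectors that vanish on $\lceil2\eps n\rceil$ given coordinates form a space of dimension greater than $2\eps n$. This space contains a vector with more than $2\eps n$ nonzero coordinates, which is not sparse. For this vector, the average of $\phi_{[j]}$ over $\F_q$ is its proportion of zero coordinates, so it is at least $2\eps$. Goodness bounds the same average by $\eps+1/q$.
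\end{proof}

Adding a row and column changes the corank by at most one. Say that step $j+1$ \emph{fails} at $\lambda$ if $\kappa_{j+1}(\lambda)\ge\max(\kappa_j(\lambda),1)$. Put $r=\lfloor\gamma\log n/4\rfloor$, and call the step \emph{typical} if the vector $x$ in \eqref{e:border} has at least $r$ ones. By Chernoff's bound, a step is atypical with probability at most $n^{-\gamma/10}$.

\begin{lemma}\label{l:step}
Condition on a matrix $M_j$ that is good at $q$, where $n_0\le j<n$. Let $\lambda_1,\dots,\lambda_k$ be distinct and admissible, with $k\le4$. The probability that step $j+1$ is typical and fails at every $\lambda_i$ is at most $(1+o(1))q^{-k}$.
\end{lemma}

\begin{proof}
If $\kappa_j(\lambda_i)\ge1$, fix a nonzero kernel vector $v_i$. By goodness it is not sparse. Failure implies $(x+x^*)\cdot v_i=0$, since otherwise the rank increases by two. If $\kappa_j(\lambda_i)=0$, put $G_i=(M_j-\lambda_i)^{-1}$. Failure then means
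\[
(x+x^*)^TG_i(x+x^*)=m_{j+1,j+1}-\lambda_i.
\]
We must bound the probability that these $k$ equations hold.

As in the proof of Lemma~\ref{l:rows}, reveal all but $r$ of the ones in $x$. At the cost of a factor $1+o(1)$, we may take the last $r$ positions to be independent and uniform in a set $U\subset[j]$, which is a uniformly random subset of size at least $j/4$. Consider the vectors $\sum\theta_iv_i$, and the vectors $\sum\theta_iG_iu$ with $|\supp u|\le h$. There are polynomially many of them. By Lemma~\ref{l:sample}, we may assume that for each one, the normalized exponential sums over $U$ and over $[j]$ differ by at most $\eps$.

Let $\Phi(\theta)$ be the Fourier coefficient, at $\theta\in\F_q^k\setminus\{0\}$, of the joint law of the left sides of our equations. It suffices to prove $|\Phi(\theta)|\le2q^{-5}$.

If $\theta$ involves only linear equations, goodness gives $|\Phi(\theta)|\le(2\eps)^r\le q^{-10}$. Otherwise we decouple, as in \cite{CTV}. Write the random part of $x$ as $y+z$, where $y$ is the sum of $h/2$ of the random basis vectors and $z$ is the sum of the others. Let $y'$ be an independent copy of $y$. By the Cauchy--Schwarz inequality,
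\[
|\Phi(\theta)|^2\le\E_{y,y'}\Big|\E_z\,e\Big(2z\cdot\sum_i\theta_iG_i(y-y')\Big)\Big|,
\]
where the sum runs over the quadratic equations.

Each $G_i(y-y')$ is a $\lambda_i$-quasimode. If $y-y'$ is not supported in $B$, then none of them is sparse. In that case the inner expectation is at most $(2\eps)^{r-h/2}\le q^{-10}$ in absolute value. If $y-y'$ is supported in $B$, then every position of $y$ lies in $B\cup\supp y'$. This has probability at most $(Cn^{-\gamma/2})^{h/2}\le q^{-10}$.
\end{proof}

Let $N_q$ count the $4$-tuples of distinct admissible $\lambda_i\in\F_q$ with $\kappa_n(\lambda_i)\ge1$ for all $i$. A tuple is counted twice if $\kappa_n(\lambda_1)\ge2$.

\begin{proposition}\label{p:roots}
There is an event $\mathcal E$ of probability $1-o(1)$, on which $M_n$ is good at every $q$, such that $\E[N_q\one_{\mathcal E}]\le1+o(1)$ uniformly in $q$.
\end{proposition}

\begin{proof}
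Let $\ell_0$ be a large constant. Let $\mathcal E$ be the event that every $M_j$ with $n_0\le j\le n$ is good at every $q$, and that the last $\ell_0$ steps are typical. Fix a tuple, and suppose that $\mathcal E$ holds and $\kappa_n(\lambda_i)\ge1$ for all $i$.

Let $n-\ell_i$ be the last time $j\ge n_0$ with $\kappa_j(\lambda_i)=0$. Each later step either fails at $\lambda_i$ or lowers the corank. So at least $(\ell_i+\kappa_n(\lambda_i))/2$ of the last $\ell_i$ steps fail at $\lambda_i$. If there is no such time, put $\ell_i=n-n_0$. Then Lemma~\ref{l:corank} shows that at least $\ell_i/3$ of these steps fail.

By Lemma~\ref{l:step}, a step taken from a good matrix fails at $\lambda_i$ with conditional probability at most $2n^{-\gamma/10}$. So the case $\max_i\ell_i>\ell_0$ has probability at most
\[
4\sum_{\ell>\ell_0}2^\ell(2n^{-\gamma/10})^{\ell/3}\le q^{-5},
\]
provided $\ell_0$ is large enough.

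Otherwise, consider the set of pairs $(j,i)$ such that $j>n-\ell_0$ and step $j$ fails at $\lambda_i$. There are boundedly many possibilities for this set. By Lemma~\ref{l:step}, it has five or more elements with probability $O(q^{-5})$. If it has at most four, then $\ell_i=\kappa_n(\lambda_i)=1$ for every $i$. The last step then fails at all four residues, which has probability at most $(1+o(1))q^{-4}$. Summing over fewer than $q^4$ tuples proves the claim.
\end{proof}

\subsection{Proof of Theorems \ref{thm:graph} and \ref{thm:perturb}}
We use the theorem of Cureton and Thorner in the form recorded in \cite[Section 3.1]{CGHN}.

\begin{theorem}[{\cite[Theorem 1.1]{CT}}]\label{thm:CT}
For every number field $E$, the Dedekind zeta function $\zeta_E(s)$ has no zero with $\operatorname{Re}s>31/32$.
\end{theorem}

Fix a smooth function $W\ge0$ supported in $[1,2]$ with integral $1$, and put $X=n^a/2$. Let $\pi_E(q)$ be the number of prime ideals of $E$ of norm $q$, and let $\Delta_E$ be the discriminant of $E$.

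\begin{lemma}\label{l:PIT}
Uniformly in $E$,
\[
\sum_q\pi_E(q)W(q/X)\log q=X+O\big(X^{31/32}(\log|\Delta_E|+[E:\Q])\big).
\]
\end{lemma}

\begin{proof}
Let $\widetilde W$ be the Mellin transform of $W$, and $\Lambda_E$ the von Mangoldt function of $E$. The explicit formula gives
\[
\sum_{\mathfrak a}\Lambda_E(\mathfrak a)W(\mathrm N\mathfrak a/X)=X-\sum_sX^s\widetilde W(s)+O([E:\Q]),
\]
where $s$ runs over the nontrivial zeros of $\zeta_E$. The function $\widetilde W$ decays faster than any power in the critical strip. There are $O(\log|\Delta_E|+[E:\Q]\log(|T|+2))$ zeros with $|\operatorname{Im}s-T|\le1$, by \cite[Lemma 5.4]{LO}. Now apply Theorem~\ref{thm:CT}. Ideals whose norm is not prime contribute $O([E:\Q]\sqrt X\log X)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:graph} and \ref{thm:perturb}]
Work on the event $\mathcal E$ of Proposition~\ref{p:roots}. The eigenvalues of $M_n$ are at most $\exp(O(n^b))$ in absolute value. So every squarefree monic integer divisor of $\chi_{M_n}$ has discriminant at most $\exp(O(n^{b+2}))$.

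Let $\mu$ be an eigenvalue. By Lemma~\ref{l:PIT}, the field $\Q(\mu)$ has a prime ideal of norm $q$ for some $q\in[X,2X]$. Since $M_n$ is real symmetric, the multiplicity of $\mu$ is the corank of $M_n-\mu$. The corank cannot decrease on reduction modulo a prime ideal. By Lemma~\ref{l:corank}, every eigenvalue therefore has multiplicity at most $5\eps n$.

Let $\Omega$ be the set of eigenvalues that are not roots of $\Pi$, and put $f=\prod_{\mu\in\Omega}(t-\mu)\in\Z[t]$. Our choice of $\eps$ gives $|\Omega|\ge25$. Let $Z$ be the number of Galois orbits on $4$-tuples of distinct elements of $\Omega$, where an orbit is counted twice if its first entry is a multiple eigenvalue. Then $Z\ge1$.

For each orbit $O$, let $E_O$ be the field generated by one of its tuples. The degrees of these fields sum to at most $n^4$. The root discriminant of a compositum is at most the product of the root discriminants. Hence
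\[
\sum_O\log|\Delta_{E_O}|\le4n^4\log|\disc f|=O(n^{b+6}).
\]

Discard the $O(n^{b+2})$ primes that divide $\disc f$ or the resultant of $f$ and $\Pi$. For any other $q$, the roots of $f$ in $\F_q$ are admissible. The number of $4$-tuples of distinct roots in $\F_q$ is the number of fixed points of Frobenius on tuples, which equals $\sum_O\pi_{E_O}(q)$. If an orbit is counted twice in $Z$, then its reductions have $\kappa_n(\lambda_1)\ge2$ and are counted twice in $N_q$.

Lemma~\ref{l:PIT} and the choice of $a$ now give
\[
Z\le\frac1X\sum_qN_qW(q/X)\log q+o(1)\qquad\text{on }\mathcal E.
\]
Take expectations, and use Proposition~\ref{p:roots} together with Lemma~\ref{l:PIT} for $E=\Q$. We obtain $\E[Z\one_{\mathcal E}]\le1+o(1)$. Since $Z$ is a positive integer on $\mathcal E$, we conclude that $Z=1$ with probability $1-o(1)$.

When $Z=1$, the Galois group is $4$-transitive on $\Omega$, and every element of $\Omega$ is a simple eigenvalue. In particular $f$ is irreducible. A $4$-transitive group of degree at least $25$ contains the alternating group, by the classification of finite simple groups \cite[Section 7.3]{DM}. Every root of $g=\chi_{M_n}/f$ is a root of $\Pi$.

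In Case I we have $\Pi=1$. This proves Theorem~\ref{thm:perturb}, and also Theorem~\ref{thm:graph} for $\gamma>1$. In Case II we have $\deg g\le5\eps n\deg\Pi$. Since $\eps$ may be taken arbitrarily small, $\deg g=o(n)$. Finally, if $\gamma>1/2$, then $K\le1$ and $g$ is a power of $t$. Costello and Vu \cite{CV} proved that for $\gamma\log n/n\le p\le1/2$ with $\gamma>1/2$, the corank of $A_n$ equals the number of isolated vertices with probability $1-o(1)$. This identifies $g$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hitting} and Corollary \ref{cor:vectors}}

\begin{proof}[Proof of Theorem \ref{thm:hitting}]
Give the edges independent uniform weights in $[0,1]$. Let $G_p$ consist of the edges of weight at most $p$, and let $\tau$ be the first $p$ at which $G_p$ has no isolated vertex. Let $\mathcal B$ be the set of graphs without isolated vertices for which the conclusion fails. Fix $x>0$, and let $I=\{p:|np-\log n|\le x\}$. By Theorem~\ref{thm:graph} with $\gamma=3/4$, we have $\P(G_p\in\mathcal B)=o(1)$ uniformly on $I$.

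The edge of weight $\tau$ has an endpoint of degree one in $G_\tau$. Let $Y_p$ be the number of edges of $G_p$ with such an endpoint. Summing over the possible last edge and integrating over its weight gives
\[
\P(\tau\in I,\ G_\tau\in\mathcal B)\le\int_I\frac1p\,\E\big[Y_p\one_{G_p\in\mathcal B}\big]\,dp.
\]
On $I$, the number of vertices of degree one has second moment $O_x(\log^2n)$, and hence so does $Y_p$. By the Cauchy--Schwarz inequality, the integrand is $o(n)$. The interval $I$ has length $2x/n$, so the integral is $o(1)$. Since $\limsup_n\P(\tau\notin I)\to0$ as $x\to\infty$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vectors}]
An irreducible polynomial over $\Q$ has simple roots. A coincidence between two differences would be a nontrivial integer relation among at most four eigenvalues. By $4$-transitivity, we can move one eigenvalue with nonzero coefficient while fixing the others in the relation. This forces two eigenvalues to be equal, which proves (i).

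For (ii), each eigenspace is spanned by a vector with algebraic coordinates, and the Galois group permutes the eigenspaces transitively. A rational vector orthogonal to one eigenvector is therefore orthogonal to all of them, and so is zero.
\end{proof}

\end{document}
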